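\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\frakp}{\mathfrak{p}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\LD}{LD}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{Automatic abelian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that an abelian group has an automatic presentation if and only if it is the direct sum of a countable group of finite exponent, finitely many Pr\"ufer groups and a subgroup of some $\ZZ[1/N]^d$ whose $p$-adic invariants are algebraic. We also show that every automatic presentation of $(\ZZ,+)$ is equivalent to a Pisot numeration system. In particular, the order on $\ZZ$ is always regular, which answers a question of Khoussainov. Both results come from a structure theorem, which says that every automatic presentation of an abelian group is a sum of algebraic dilates in disguise.
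\end{abstract}

\section{Introduction}

An \emph{automatic presentation} of an abelian group $G$ gives each element a distinct word over a finite alphabet, its \emph{name}, so that the names form a regular language and a finite automaton reading three names in parallel can decide whether $x+y=z$. A group with such a presentation is called \emph{automatic} or \emph{FA-presentable}. The notion goes back to Hodgson~\cite{H83} and to Khoussainov and Nerode~\cite{KN95} and differs from the one with the same name in geometric group theory. The model example is $\ZZ$ written in binary.

The automatic members of several classes of structures have been completely determined. This was done for ordinals by Delhomm\'e~\cite{D04}, for Boolean algebras and integral domains by Khoussainov, Nies, Rubin and Stephan~\cite{KNRS07} and for finitely generated groups by Oliver and Thomas~\cite{OT05}. Abelian groups have proved harder (see, for example,~\cite{KN08,N07,T11}).

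\begin{prob}\label{prob:groups}
Which abelian groups are automatic?
\end{prob}

The basic examples are $\ZZ[1/N]$, the Pr\"ufer groups $\ZZ(p^\infty)$ and the countable groups of finite exponent, while Nies and Semukhin~\cite{NS09} found indecomposable torsion-free examples of higher rank. In the other direction, an automatic abelian group has finite torsion-free rank~\cite{KNRS07}, and Tsankov~\cite{T11} used Freiman's theorem to settle the long-standing case of $\QQ$, showing that it is not automatic. The strongest restriction known to us is due to Braun and Str\"ungmann~\cite{BS11}, who extended his method to show that a torsion-free automatic abelian group is an extension of $\ZZ^d$ by finitely many Pr\"ufer groups. This cannot be the whole answer, since there are uncountably many such extensions and only countably many automata.

The missing condition is $p$-adic. If $\ZZ^d\subseteq G\subseteq\QQ^d$ and $p$ is prime, write $G_p=\ZZ_pG\subseteq\QQ_p^d$ and let $V_p(G)$ be the largest $\QQ_p$-subspace contained in $G_p$.

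\begin{defn}
A torsion-free abelian group is \emph{of algebraic type} if it is isomorphic to a group $G$ with $\ZZ^d\subseteq G\subseteq\ZZ[1/N]^d$ for some $d\ge0$ and $N\ge1$ such that each $V_p(G)$ is spanned by vectors whose coordinates are algebraic over $\QQ$.
\end{defn}

Our first result solves Problem~\ref{prob:groups}. Here and below, rank means torsion-free rank.

\begin{thm}\label{thm:groups}
The following are equivalent for an abelian group $G$:
\begin{enumerate}
\item $G$ is automatic.
\item $G$ is a quotient, as an abelian group, of a finitely generated $\ZZ[X]$-module of finite rank.
\item $G$ is the direct sum of a countable group of finite exponent, finitely many Pr\"ufer groups and a torsion-free group of algebraic type.
\end{enumerate}
\end{thm}

For instance, if $\alpha\in\ZZ_p$, then the group $\{(x,y)\in\ZZ[1/p]^2:y-\alpha x\in\ZZ_p\}$ is an extension of $\ZZ^2$ by $\ZZ(p^\infty)$, and its subspace $V_p$ is spanned by $(1,\alpha)$. It is therefore automatic precisely when $\alpha$ is algebraic.

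One may also fix the group and ask for all of its presentations. A relation on $G$ is \emph{regular} in a presentation if a finite automaton can decide it from the names. For $\ZZ$, even the following question, which is usually attributed to Khoussainov (see~\cite{KRS04,S15}), has to our knowledge remained open.

\begin{prob}\label{prob:order}
Is the set of positive integers regular in every automatic presentation of $(\ZZ,+)$?
\end{prob}

The known presentations of $\ZZ$ come from Pisot numbers, that is, real algebraic integers $\beta>1$ whose other conjugates have modulus less than $1$. Given such a $\beta$, with minimal polynomial $f$, let $(u_n)_{n\ge0}$ be the linear recurrence sequence with characteristic polynomial $f$ and initial values $0,\ldots,0,1$. For a word $a=a_0a_1\cdots$ whose letters are integers, set $\val(a)=\sum_n a_nu_n$.

\begin{defn}
A relation $R\subseteq\ZZ^k$ is \emph{$\beta$-recognisable} if, for every $m$, the set of $k$-tuples of words over $\{-m,\ldots,m\}$ whose values form a tuple in $R$ is regular.
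\end{defn}

Thus $\beta=2$ gives binary and the golden ratio gives the Fibonacci system. That Pisot systems have regular addition is known from the work of Frougny~\cite{F92}, Frougny and Solomyak~\cite{FS96} and Bruy\`ere and Hansel~\cite{BH97}. Berend and Frougny~\cite{BF94} proved a converse for normalisation in a real base, where the positional form of the names is given in advance. Our second result is a converse that assumes nothing about the names.

\begin{thm}\label{thm:integers}
For every automatic presentation of $(\ZZ,+)$, there is a Pisot number $\beta$ such that the regular relations are exactly the $\beta$-recognisable ones.
\end{thm}

The proof also gives a positive answer to Problem~\ref{prob:order}.

\begin{cor}\label{cor:order}
The set of positive integers, and hence the order, is regular in every automatic presentation of $(\ZZ,+)$.
\end{cor}

\subsection{A sketch of the proof}

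Our argument has some resemblance to the method used by Conlon and Lim~\cite{CL25} to bound sums of algebraic dilates $A+\lambda_1\cdot A+\cdots+\lambda_k\cdot A$. They describe a set by its \emph{lattice density}, a downset recording how the set is spread over the steps of a flag of lattices, and show that a sumset is as large as each of its summands in every step. Their flags are built from the denominators of the $\lambda_i$, so that dilation moves the flags along themselves, while the archimedean places are handled separately through eigenspaces. They therefore begin with a dilation and construct a flag. We begin with a flag and construct a dilation. None of their theorems is used as a black box, and the argument has three steps:
\begin{enumerate}
\item Splitting the group along a flag of approximate lattices.
\item Extracting a dilation that shifts this flag.
\item Studying the resulting sum of dilates at each place of $\QQ$.
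\end{enumerate}

For Step 1, we sort the elements of $G$ by the first $n$ letters of their names. The classes, which we call cells, behave up to bounded error like the cosets of a sublattice. The set $A_n$ of elements with names of length at most $n$ meets a positive proportion of the cells, while a single well-chosen cell has positive density in itself. A counting argument resembling the sumset principle above shows that the sum of these two sets has positive density in $G$. This produces a complement $H_n$ for which $G=A_{n+O(1)}+H_n$ and the sum is nearly direct.

In Step 2, comparing these splittings for consecutive $n$ writes every element as a sum of digits, with boundedly many digits and carries available at each level. The rules for carrying are eventually periodic in $n$, so shifting by a period defines an endomorphism $M$ of a formal group of digit expansions. Up to a finite error, $A_n$ then lies in the image of a sum of dilates $D+MD+\cdots+M^{n+O(1)}D$. Since $G$ has finite rank, we can arrange that $M$ acts on a group of finite rank, which makes it algebraic.

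In Step 3, the subspace $V_p(G)$ turns out to be the image of the space on which $M$ expands $p$-adically, so it is algebraic too. Conversely, any algebraic subspace can be produced from numbers with a single prime ideal in their denominator. When $G=\ZZ$, there are no denominators and there is room for only one expanding real direction, which leads to the Pisot condition.

\subsection{Notation}

We keep to the following conventions:
\begin{itemize}
\item $\ell(w)$ is the length of a word $w=w_0w_1\cdots$. Elements of $G$ are identified with their names, and $A_n=\{x\in G:\ell(x)\le n\}$.
\item If $M$ is an endomorphism of an abelian group and $w$ is a word whose letters lie in that group, then $[w]_M=\sum_jM^jw_j$. Such words are regarded as being followed by zeros.
\item A map $t$ between abelian groups is \emph{almost additive} if $t(x)+t(y)-t(x+y)$ takes only finitely many values.
\item Implied constants may depend on the presentation, but never on the level $n$.
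\end{itemize}

\subsection{Organisation of the paper}

Section~\ref{sec:words} collects the facts we need about automata. Step 1 is carried out in Section~\ref{sec:density} and Step 2 in Section~\ref{sec:reduction}, which ends with the structure theorem. In Section~\ref{sec:construct}, we go the other way and build presentations from sums of algebraic dilates. We prove Theorem~\ref{thm:groups} in Section~\ref{sec:groups} and Theorem~\ref{thm:integers} and Corollary~\ref{cor:order} in Section~\ref{sec:integers}. Section~\ref{sec:conc} mentions some questions that we leave open.

\section{Working with words}\label{sec:words}

Words are padded on the right with a blank symbol. A relation between words is \emph{regular} if it is recognised by a finite automaton that reads one letter from each word at every step, and a function is regular if its graph is. Natural numbers used as positions are written in unary. The next lemma is standard (see~\cite{BG04,KN95}).

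\begin{lem}\label{lem:standard}
The following hold:
\begin{enumerate}
\item Any relation that is first-order definable from regular relations, with parameters, is regular. The length-lexicographic order is regular, as are the relations ``$\ell(x)\le n$'', ``$x$ and $y$ have the same first $n$ letters'' and ``the $n$th letter of $x$ is $a$''.
\item If $F$ is a regular function, then $\ell(F(x_1,\ldots,x_r))\le\max_i\ell(x_i)+O_F(1)$.
\item A regular subset of $\NN$ is eventually periodic.
\end{enumerate}
\end{lem}

The word \emph{least}, when applied to words, refers to the length-lexicographic order. Two operations on a presentation leave the regular relations on $G$ unchanged. The first is altering finitely many names, so we assume that the name of $0$ is empty. The second is \emph{blocking}, where each name is cut into blocks of a fixed length and the blocks are treated as letters.

Fix an automatic presentation of an abelian group $G$. An \emph{$n$-cell} is a non-empty set consisting of all elements whose padded names begin with a given string of length $n$. Note that
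\begin{equation}\label{eq:cell}
|P\cap A_{n+j}|=O_j(1)\qquad\text{for every $n$-cell $P$.}
\end{equation}
The following growth estimates are known~\cite{KNRS07,T11}, but we include the short proof.

\begin{lem}\label{lem:growth}
There is a constant $c$ such that the following hold:
\begin{enumerate}
\item $A_n\pm A_n\subseteq A_{n+c}$.
\item $|A_{n+j}|=O_j(|A_n|)$ and the number of $n$-cells is $O(|A_n|)$.
\item $G$ has finite rank.
\end{enumerate}
\end{lem}

\begin{proof}
The first part follows from Lemma~\ref{lem:standard}(2). Take $c$ larger than the number of states in an automaton for the language of names. Any prefix of a name can then be completed to a name using at most $c$ more letters, so every $n$-cell meets $A_{n+c}$. For $n\ge c$, there are therefore at most $|A_n|$ cells of level $n-c$, and \eqref{eq:cell} gives $|A_{n+j}|=O_j(|A_n|)$. This bound is trivial for $n<c$. The number of $n$-cells is at most $|A_{n+c}|$, which completes the second part.

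Finally, suppose that $g_1,\ldots,g_r\in A_n$ are linearly independent. By the first part, the $2^{jr}$ sums $\sum_ia_ig_i$ with $0\le a_i<2^j$ lie in $A_{n+c(j+r)}$. If the padded alphabet has $b$ letters, then $2^{jr}\le b^{n+c(j+r)}$, and letting $j\to\infty$ gives $r\le c\log_2b$.
\end{proof}

\section{Densities along the flag of cells}\label{sec:density}

In this section, we show that the partitions into $n$-cells can stand in for a flag of lattices. We first check that cells add like cosets.

\begin{lem}\label{lem:cells}
If $P$ and $Q$ are $n$-cells, then $P+Q$ and $P-Q$ each meet $O(1)$ $n$-cells.
\end{lem}

\begin{proof}
Take a deterministic automaton for the relation $x+y=z$ that allows any amount of extra padding. Let $x,x'\in P$ and $y,y'\in Q$, put $z=x+y$ and $z'=x'+y'$ and suppose that the automaton is in the same state after $n$ steps on $(x,y,z)$ as on $(x',y',z')$. It then accepts the triple that agrees with the former in the first $n$ places and with the latter afterwards. The first two words of this triple are $x'$ and $y'$, so the third is $z'$. Hence, $z$ and $z'$ lie in the same $n$-cell. The number of cells meeting $P+Q$ is thus at most the number of states. Differences are handled in the same way.
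\end{proof}

For a finite set $X\subseteq G$, arrange the numbers $|X\cap P|$, as $P$ runs over the $n$-cells, in decreasing order. They form a Young diagram $\LD_n(X)$ of area $|X|$, which is our analogue of the lattice density for a flag with two steps. Its width $\wid_n(X)$ is the number of cells that meet $X$ and its height $\hgt_n(X)$ is the largest of the $|X\cap P|$. For true cosets, \cite[Theorem~6.5]{CL25} says that the diagram of a sumset contains the rectangle with the width of one summand and the height of the other. The corresponding bound on the area survives in our setting.

\begin{lem}\label{lem:rectangle}
For all finite $X,Y\subseteq G$, we have $|X+Y|\gg\wid_n(X)\hgt_n(Y)$.
\end{lem}

\begin{proof}
Let $X'\subseteq X$ contain one point from each cell that meets $X$, and let $P$ be a cell with $|Y\cap P|=\hgt_n(Y)$. If $z=x+y$ with $x\in X'$ and $y\in Y\cap P$, then $x\in z-P$. By Lemma~\ref{lem:cells}, this leaves $O(1)$ choices for $x$. Each $z$ therefore has $O(1)$ such representations.
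\end{proof}

Combining this with Ruzsa's covering argument~\cite{R99} gives the splitting that we want.

\begin{lem}\label{lem:split}
There are a constant $c'$ and sets $H_n\subseteq G$ containing $0$ such that the relation $x\in H_n$ is regular in $(x,n)$, each $H_n$ meets $O(1)$ $n$-cells and $G=A_{n+c'}+H_n$.
\end{lem}

\begin{proof}
Fix $n$. By Lemma~\ref{lem:growth}(2), we have $\hgt_n(A_N)\gg|A_N|/|A_n|$ for all $N\ge n$. As there are finitely many $n$-cells, one of them, say $P$, attains $\hgt_n(A_N)$ for infinitely many $N$. Since $\wid_n(A_n)=|A_n|$, Lemma~\ref{lem:rectangle} shows that, for these $N$, the set $E_N=A_n+(P\cap A_N)$ has size $\gg|A_N|$.

Let $B=(A_n-A_n)+(P-P)$ and suppose that $g_i-g_j\notin B$ whenever $1\le i<j\le r$. Choose one of the above values of $N$ so large that $g_1,\ldots,g_r\in A_N$. The sets $g_i+E_N$ are disjoint and lie in $A_{N+2c}$, which has size $O(|A_N|)$. Hence, $r\le m$ for a constant $m$ that does not depend on $n$. Taking a maximal family, and repeating elements if necessary, we obtain
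\begin{equation}\label{eq:cover}
G=\{g_1,\ldots,g_m\}+(A_n-A_n)+(P-P).
\end{equation}

If $P$ is specified by one of its elements $y$, then \eqref{eq:cover} is a first-order condition on $(n,y,g_1,\ldots,g_m)$. For each $n$, choose the least possible $y$, then the least possible $g_1$ and so on. These are regular functions of $n$, so $\ell(g_i)\le n+O(1)$ by Lemma~\ref{lem:standard}(2). Therefore, $\{g_1,\ldots,g_m\}+(A_n-A_n)\subseteq A_{n+c'}$ for some constant $c'$. By Lemma~\ref{lem:cells}, we may take $H_n=P-P$ for the chosen cell $P$.
\end{proof}

\section{Reduction to a sum of dilates}\label{sec:reduction}

We now use the splittings to construct a dilation. At first, it will act on a group that may have infinite rank.

\begin{lem}\label{lem:formal}
After blocking, there are an abelian group $V$, an endomorphism $T$ of $V$, a homomorphism $\phi:V\to G$, a finite set $D_0\subseteq V$ containing $0$ and a regular function $w:G\to D_0^*$ such that $s(x)=[w(x)]_T$ is almost additive and $x-\phi(s(x))$ takes finitely many values.
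\end{lem}

\begin{proof}
Let $\pi_n(x)=x$ if $x\in A_{n+c'}$. Otherwise, let $\pi_n(x)$ be the least $a\in A_{n+c'}$ with $x-a\in H_n$. Define the \emph{digits} and \emph{carries} at level $n$ by
\[
d_n(x)=\pi_{n+1}(x)-\pi_n(x),\qquad \kappa_n(x,y)=\pi_n(x)+\pi_n(y)-\pi_n(x+y).
\]
These are regular functions which, for fixed $x$ and $y$, vanish when $n$ is large. They satisfy
\begin{equation}\label{eq:carry}
d_n(x)+d_n(y)-d_n(x+y)=\kappa_{n+1}(x,y)-\kappa_n(x,y).
\end{equation}
Every digit at level $n$ lies in $H_n-H_{n+1}$ and every carry lies in $H_n-H_n-H_n$. Since each $(n+1)$-cell is contained in an $n$-cell, both sets meet $O(1)$ $n$-cells by Lemma~\ref{lem:cells}. The digits and carries also lie in $A_{n+O(1)}$. By \eqref{eq:cell}, the set $C_n$ of all digits and carries at level $n$ therefore has size at most some constant $m$.

Set $e_0(n)=0$ and let $e_1(n),\ldots,e_m(n)$ list the non-zero elements of $C_n$ in increasing order, followed by zeros. Each $e_i$ is a regular function. The \emph{index} of an element of $C_n$ is the smallest $i$ for which it equals $e_i(n)$. For each choice of $i_1,\ldots,i_5$, the set of $n$ such that
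\begin{equation}\label{eq:local}
e_{i_1}(n)+e_{i_2}(n)-e_{i_3}(n)=e_{i_4}(n+1)-e_{i_5}(n)
\end{equation}
is regular. We may thus choose $p\ge1$ so that all of these sets have period $p$ on $n\ge p$.

Let $V$ be the abelian group with generators $\varepsilon_{i,n}$, for $0\le i\le m$ and $n\ge p$, subject to the relations $\varepsilon_{0,n}=0$ and
\[
\varepsilon_{i_1,n}+\varepsilon_{i_2,n}-\varepsilon_{i_3,n}=\varepsilon_{i_4,n+1}-\varepsilon_{i_5,n}
\qquad\text{whenever \eqref{eq:local} holds.}
\]
Then $\phi(\varepsilon_{i,n})=e_i(n)$ defines a homomorphism and, by periodicity, $T\varepsilon_{i,n}=\varepsilon_{i,n+p}$ defines an endomorphism. Writing $i_n(x)$ for the index of $d_n(x)$, put
\[
s(x)=\sum_{n\ge p}\varepsilon_{i_n(x),n},
\]
which is a finite sum. We have $\phi(s(x))=x-\pi_p(x)$, and $\pi_p$ takes finitely many values. Each instance of \eqref{eq:carry} with $n\ge p$ lifts to a defining relation of $V$. Summing these relations, we find that $s(x)+s(y)-s(x+y)=-\varepsilon_{i,p}$, where $i$ is the index of $\kappa_p(x,y)$. Hence, $s$ is almost additive.

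Finally, $s(x)=\sum_jT^jw_j(x)$, where
\[
w_j(x)=\sum_{n=p}^{2p-1}\varepsilon_{i_{n+pj}(x),n}.
\]
These elements lie in a finite set $D_0$. After cutting names into blocks of length $p$, each condition $w_j(x)=a$ is regular in $(x,j)$. The word $w(x)=w_0(x)w_1(x)\cdots$, with its trailing zeros removed, is therefore a regular function of $x$.
\end{proof}

The elements $s(x)$ generate a group of finite rank, but this group need not be invariant under $T$. We remedy this by changing the digits, which yields our structure theorem.

\begin{thm}\label{thm:structure}
After blocking, there are an abelian group $\Lambda$ of finite rank, an endomorphism $M$ of $\Lambda$, a homomorphism $\phi:\Lambda\to G$, a finite set $D\subseteq\Lambda$ containing $0$ and a regular function $y:G\to D^*$ such that $\bigcup_{j\ge0}M^jD$ generates $\Lambda$ and the map $t(x)=[y(x)]_M$ has the following properties:
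\begin{enumerate}
\item $x-\phi(t(x))$ takes finitely many values.
\item $t$ is almost additive.
\item There is a finite set $F\subseteq\Lambda$ with $M^jD\subseteq t(G)+F$ for all $j\ge0$.
\end{enumerate}
\end{thm}

\begin{proof}
Keep the notation of Lemma~\ref{lem:formal} and let $S=s(G)$. The words $w(x)0^k$, for $x\in G$ and $k\ge0$, form a regular language. Fix a deterministic automaton for it and write $\rho a$ for the state reached from $\rho$ by the letter $a$. Call $\rho$ \emph{live} if some word leads from it to acceptance, and let $\gamma_\rho$ be a shortest such word. When $\rho a$ is live, set
\[
z(\rho,a)=a+T[\gamma_{\rho a}]_T-[\gamma_\rho]_T.
\]
If a word $u$ of length $n$ leads from the initial state to $\rho$, then $u\gamma_\rho$ and $ua\gamma_{\rho a}$ are both accepted, so
\begin{equation}\label{eq:difference}
T^nz(\rho,a)=[ua\gamma_{\rho a}]_T-[u\gamma_\rho]_T\in S-S.
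\end{equation}

Choose $q\ge1$ so that the set of states reachable in exactly $n$ steps has period $q$ on $n\ge q$. Let $Y$ consist of $0$ and all the elements $T^nz(\rho,a)$ where $q\le n<2q$, the state $\rho$ is reachable in exactly $n$ steps and $\rho a$ is live. Put $M=T^q$. By \eqref{eq:difference} and the choice of $q$, we have $M^jY\subseteq S-S$ for all $j\ge0$. Let $D$ be the $q$-fold sumset of $Y$ and let $\Lambda$ be the subgroup of $V$ generated by $\bigcup_jM^jD$.

Given $x\in G$, let $\rho_n$ be the state after the first $n$ letters of $w(x)00\cdots$ and let $s_n(x)$ be the value of those letters followed by $\gamma_{\rho_n}$. Then $s_{n+1}(x)-s_n(x)=T^nz(\rho_n,w_n(x))$. For $n\ge\ell(w(x))$, the state $\rho_n$ is accepting, so $s_n(x)=s(x)$ and $z(\rho_n,w_n(x))=0$. It follows that
\[
s(x)=s_q(x)+\sum_{j\ge0}M^jy_j(x),\qquad\text{where}\quad
y_j(x)=\sum_{n=q}^{2q-1}T^nz(\rho_{n+qj},w_{n+qj}(x))\in D.
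\]
The $y_j(x)$ are produced by running a finite automaton along $w(x)$, so $y$ is regular once names are cut into blocks of length $q$.

Since $s_q$ takes finitely many values, so does $s-t$, and properties (1) and (2) are inherited from $s$. Each element of $M^jD$ is a sum of $q$ elements of $S-S$. By almost additivity, it differs from an element of $S$, and so from an element of $t(G)$, by a member of a fixed finite set. This is (3). Lastly, (2) and (3) show that $t$ induces a surjective homomorphism from $G$ to the quotient of $\Lambda$ by a finitely generated subgroup. Thus, $\Lambda$ has finite rank by Lemma~\ref{lem:growth}(3).
\end{proof}

\section{Presentations from algebraic dilates}\label{sec:construct}

Let $W=\QQ^e$ and let $M$ be a linear map of $W$. For each place $v$ of $\QQ$, factor the characteristic polynomial of $M$ over $\QQ_v$ into monic polynomials $f_v^+f_v^-$, where $f_v^+$ collects the roots with $|\cdot|_v>1$. Then
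\[
W_v:=\QQ_v^e=W_v^+\oplus W_v^-,\qquad\text{where}\quad W_v^\pm=\ker f_v^\pm(M).
\]
On $W_v^+$, the map $M$ is invertible and $M^{-j}$ decays geometrically. If $p$ is prime, then $f_p^-\in\ZZ_p[X]$, so any finite subset of $W_p^-$ generates a $\ZZ_p[M]$-module that is finitely generated over $\ZZ_p$.

Given a linear map $\phi:W\to\QQ^d$, we call $(M,\phi)$ \emph{admissible} if $M$ is invertible and has no complex eigenvalue of modulus $1$, the map $\phi$ is injective on $W_v^+$ for every $v$ and $\phi(W_\infty^+)=\RR^d$. For such a pair, let $N$ be any positive integer for which the entries of $M$, $M^{-1}$ and $\phi$ lie in $\ZZ[1/N]$. The group $R=\ZZ[1/N]^e$ embeds as a discrete subgroup of
\[
\WW=W_\infty\times\prod_{p\mid N}W_p=\WW^+\oplus\WW^-,
\]
and $\WW=R+\Omega$, where $\Omega=[-1,1]^e\times\prod_{p\mid N}\ZZ_p^e$. We write $x^\pm$ for the components of $x$ in $\WW^\pm$.

The next lemma is a form of the usual carry automaton for Pisot bases~\cite{BF94,F92}, with finite places allowed as in the rational base systems of~\cite{AFS08}.

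\begin{lem}\label{lem:zero}
Suppose that $(M,\phi)$ is admissible, $D\subseteq W$ is finite and $g\in\QQ^d$. Then the language $\{w\in D^*:\phi([w]_M)=g\}$ is regular.
\end{lem}

\begin{proof}
Enlarge $N$ so that $D\subseteq R$. The components $[w]_M^-$ are bounded uniformly over $w\in D^*$, by a geometric series at $\infty$ and by the remark above at each prime. If $x=[w]_M$ and $\phi(x)=g$, then $\phi(x^+)=g-\phi(x^-)$ is bounded at each place, so $x^+$ is bounded by injectivity. As $R$ is discrete, $x$ lies in a finite set $X_0\subseteq\phi^{-1}(g)$ that does not depend on $w$.

For such a word $w$, let $c_n=[w_nw_{n+1}\cdots]_M\in R$. Then $c_n^-$ is bounded, and the identity
\[
c_n=M^{-n}x-\sum_{j<n}M^{j-n}w_j
\]
shows that $c_n^+$ is bounded as well. Hence, all the $c_n$ lie in a fixed finite set $C\supseteq X_0\cup\{0\}$. The language is recognised by the non-deterministic automaton with states $C$, initial states $X_0$ and final state $0$ which may pass from $c$ to $c'$ on the letter $a$ whenever $c=a+Mc'$.
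\end{proof}

To obtain a presentation, we also need a finite set of digits that represents every element.

\begin{lem}\label{lem:construct}
Suppose that $(M,\phi)$ is admissible and $N$ is as above. Then there is a group $\Lambda$ with $\ZZ^e\subseteq\Lambda\subseteq R$ such that $\phi(\Lambda)$ is automatic and, for every prime $p$, we have $\ZZ_p\Lambda=W_p^+\oplus U_p$ for some finitely generated $\ZZ_p$-module $U_p\subseteq W_p^-$.
\end{lem}

\begin{proof}
For $p\mid N$, let $U_p$ be the $\ZZ_p[M]$-module generated by the projection of $\ZZ_p^e$ to $W_p^-$. Let $\Lambda$ be the set of $x\in R$ that lie in $W_p^+\oplus U_p$ for all $p\mid N$. Then $\ZZ^e\subseteq\Lambda$ and $M\Lambda\subseteq\Lambda$. Since $R$ is dense in $\prod_{p\mid N}W_p$ and each $W_p^+\oplus U_p$ is open, $\ZZ_p\Lambda$ has the stated form. For $p\nmid N$, we have $W_p^+=0$ and $\ZZ_p\Lambda=\ZZ_p^e$.

The group $\ZZ^e\cap\ker\phi$ is a lattice in the real kernel of $\phi$. This kernel projects onto $W_\infty^-$, because $\phi(W_\infty^+)=\RR^d$. Every element of $\phi(\Lambda)$ can therefore be written as $\phi(x)$, where $x\in\Lambda$ and $x^-$ lies in a fixed compact set $\Omega'$.

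Set $t_0=x$ and, for $n\ge1$, choose $t_n\in R$ with $t_n-M^{-n}x^+\in\Omega$. Since $M^{-n}x^+\to0$, we may take $t_n=0$ for all large $n$. Each $t_n$ belongs to $\Lambda$. The elements $w_n=t_n-Mt_{n+1}$ belong to $\Lambda$ and to the compact set $(\Omega\cup\Omega')-M\Omega$, so they lie in a finite set $D\subseteq\Lambda$ that does not depend on $x$. By telescoping, $x=[w]_M$.

Thus, $w\mapsto\phi([w]_M)$ maps $D^*$ onto $\phi(\Lambda)$, and we may assume that $0\in D$. Applying Lemma~\ref{lem:zero} to letterwise sums and differences shows that equality and addition of values are regular relations on $D^*$. Naming each element by its least representative gives an automatic presentation.
\end{proof}

\section{Proof of the classification}\label{sec:groups}

Before proving Theorem~\ref{thm:groups}, we check that the subspaces $V_p$ decide whether a subgroup of $\ZZ[1/N]^d$ is automatic.

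\begin{lem}\label{lem:commensurable}
Suppose that $G$ and $G'$ both lie between $\ZZ^d$ and $\ZZ[1/N]^d$ and that $V_p(G)=V_p(G')$ for all $p$. If $G'$ is automatic, then so is $G$.
\end{lem}

\begin{proof}
Write $V_p$ for the common subspace. The $\ZZ_p$-module $G_p/V_p$ is open in $\QQ_p^d/V_p$, and hence closed. It is also bounded, since otherwise rescaling large elements and passing to a limit would produce a line inside it. The same holds for $G_p'/V_p$, while $G_p=G_p'=\ZZ_p^d$ for $p\nmid N$. There is therefore some $m\ge1$ with $mG_p\subseteq G_p'$ and $mG_p'\subseteq G_p$ for all $p$.

The group $G/\ZZ^d$ is the direct sum of its primary parts $G_p/\ZZ_p^d$, so $G$ consists of the rational vectors that lie in every $G_p$, and similarly for $G'$. It follows that $m^2G'\subseteq mG\subseteq G'$. As $G'/m^2G'$ is finite, $mG$ is a finite union of cosets of $m^2G'$. It is thus definable in $G'$, and so it is regular. Since $G\cong mG$, we are done.
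\end{proof}

We use four classical facts about abelian groups~\cite[\S\S17, 21, 25, 27]{Fu70}. A group of finite exponent is a direct sum of cyclic groups. A divisible subgroup is a direct summand. A torsion subgroup is a direct summand if it has finite exponent and the quotient is torsion-free. Finally, a group is Artinian if and only if it is the direct sum of a finite group and finitely many Pr\"ufer groups.

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
$1\Rightarrow2$: In Theorem~\ref{thm:structure}, $\Lambda$ is a finitely generated $\ZZ[X]$-module of finite rank, with $X$ acting as $M$. By property (1) of that theorem, $G$ is generated by $\phi(\Lambda)$ and finitely many other elements. Hence, $G$ is a quotient of $\Lambda\oplus\ZZ^r$ for some $r$, where we let $X$ act as $0$ on $\ZZ^r$.

\vspace{2mm}\noindent
$2\Rightarrow3$: Let $G$ be a quotient of a finitely generated $\ZZ[X]$-module of finite rank. The torsion subgroup of this module is a submodule, so it is finitely generated over $\ZZ[X]$ and has finite exponent. Let $B$ be its image in $G$ and let $\Lambda$ be the module modulo its torsion. Then $\Lambda=\ZZ[M]D\subseteq W=\QQ^e$ for some rational matrix $M$ and finite set $D$, where $\Lambda$ spans $W$. In particular, $\Lambda\subseteq\ZZ[1/N]^e$ for some $N$. Write $G/B=\Lambda/J$.

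We first deal with the torsion subgroup $G_t$ of $G$. Choose a finitely generated subgroup $J_0\subseteq J$ with the same rank as $J$. Then $G_t/B$ is a subquotient of $(\QQ J_0\cap\ZZ[1/N]^e)/J_0$, so it is Artinian. If $mB=0$, then $mG_t$ is a quotient of $G_t/B$ and is Artinian too. Replacing $m$ by a multiple, we may assume that $mG_t$ is a finite direct sum of Pr\"ufer groups. Hence, $G=mG_t\oplus G_1$, where the torsion subgroup of $G_1$ is isomorphic to $G_t/mG_t$. This subgroup is countable and has finite exponent, so it splits off in turn.

It remains to show that $G'=G/G_t$ is of algebraic type. We have $G'=\phi(\Lambda)$ for a surjective linear map $\phi:W\to\QQ^d$. Choosing a basis inside $G'$ and enlarging $N$, we may assume that $\ZZ^d\subseteq G'\subseteq\ZZ[1/N]^d$. Fix a prime $p$. The module $\ZZ_p\Lambda$ is open in $W_p$ and is mapped into itself by $M$. If $x\in W_p^+$, then $M^{-j}x\in\ZZ_p\Lambda$ for large $j$, so $x\in\ZZ_p\Lambda$. On the other hand, the projection of $\ZZ_p\Lambda$ to $W_p^-$ is finitely generated. Therefore, $G_p'$ is the sum of $\phi(W_p^+)$ and a compact module, which means that
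\[
V_p(G')=\phi(W_p^+)=\phi(\ker f_p^+(M)).
\]
The roots of $f_p^+$ are eigenvalues of $M$, so its coefficients are algebraic. As $M$ and $\phi$ are rational, $V_p(G')$ is spanned by vectors with algebraic coordinates.

\vspace{2mm}\noindent
$3\Rightarrow1$: A finite direct sum of automatic groups is automatic, since names can be written in parallel. A countable group of finite exponent is a finite direct sum of finite groups and groups $\bigoplus_\NN\ZZ/m\ZZ$, where addition is letterwise. The group $\ZZ(p^\infty)=\ZZ[1/p]/\ZZ$ is presented by expansions in base $p$. We may thus assume that $\ZZ^d\subseteq G\subseteq\ZZ[1/N]^d$ and that each $V_p(G)$ has a basis of algebraic vectors. Only finitely many of these bases are non-empty.

Let $b=(b_1,\ldots,b_d)$ be one of the basis vectors of $V_p(G)$ and let $K_b\subseteq\QQ_p$ be the number field generated by its coordinates. The inclusion in $\QQ_p$ determines a prime ideal $\frakp$ of $K_b$ at which the completion is $\QQ_p$. The covolume of $\frakp^{-k}$ in $K_b\otimes\RR$ tends to $0$ as $k\to\infty$. By Minkowski's theorem, for large $k$ it contains some $\lambda_b\ne0$ all of whose complex conjugates have modulus less than $1$. (Such numbers are Chabauty's $p$-adic analogues of Pisot numbers~\cite{C50}.) Since $\lambda_b$ cannot be an algebraic integer, it has absolute value greater than $1$ at $\frakp$, and it does so at no other place. Define $\phi_b:K_b\to\QQ^d$ by
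\[
\phi_b(x)=(\Tr(xb_1),\ldots,\Tr(xb_d)),
\]
where $\Tr$ is the trace from $K_b$ to $\QQ$. The algebra $K_b\otimes\QQ_p$ is the product of the completions above $p$, and the trace is the sum of the local traces. The subspace on which $\lambda_b$ expands is the factor $\QQ_p$ corresponding to $\frakp$, and on this factor $\phi_b(x)=xb$.

Now let $W=\QQ^d\oplus\bigoplus_bK_b$, where $b$ runs over the chosen bases for all primes. Let $M$ act as $2$ on $\QQ^d$ and as $\lambda_b$ on $K_b$, and let $\phi$ be the identity on $\QQ^d$ and $\phi_b$ on $K_b$. Then $\phi$ maps $W_\infty^+$ bijectively to $\RR^d$ and each $W_p^+$ bijectively to $V_p(G)$, so $(M,\phi)$ is admissible. Extend the standard basis of $\QQ^d$ to a basis of $W$ and enlarge $N$ as needed. Lemma~\ref{lem:construct} gives an automatic group $G'=\phi(\Lambda)$ between $\ZZ^d$ and $\ZZ[1/N]^d$ with $V_p(G')=\phi(W_p^+)=V_p(G)$ for all $p$. By Lemma~\ref{lem:commensurable}, $G$ is automatic.
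\end{proof}

\section{Presentations of the integers}\label{sec:integers}

Fix an automatic presentation of $\ZZ$. In this case, Theorem~\ref{thm:structure} takes a particularly simple form.

\begin{lem}\label{lem:pisot}
After blocking, there are a Pisot number $\beta$, a finite subset $D$ of $K=\QQ(\beta)\subseteq\RR$ and a regular function $y:\ZZ\to D^*$ such that $t(x)=[y(x)]_\beta$ satisfies $t(x)=x+O(1)$ and $\Tr(t(x))-x$ takes finitely many values.
\end{lem}

\begin{proof}
Apply Theorem~\ref{thm:structure}. Since $\phi$ vanishes on torsion, we may factor the torsion out of $\Lambda$. Almost additivity shows that $t(\ZZ)$ lies in a finitely generated group, so property (3) gives $\Lambda\cong\ZZ^e$. In particular, $M$ is an integer matrix.

By the standard argument of Hyers~\cite{Hy41}, the limit of $2^{-k}t(2^kx)$ in $\RR^e$ exists, is additive in $x$ and lies within $O(1)$ of $t(x)$. Hence,
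\begin{equation}\label{eq:line}
t(x)=xv+O(1)
\end{equation}
for some $v\in\RR^e$, and $\phi(v)=1$ by property (1). By property (3), all of the sets $M^jD$ lie within a bounded distance of the line $\RR v$. We also note that, by Lemmas~\ref{lem:growth}(1) and~\ref{lem:standard}(2),
\begin{equation}\label{eq:short}
\ell(y(x))=O(j)\qquad\text{for }0\le x\le2^j,\ j\ge1.
\end{equation}

If the spectral radius of $M$ were at most $1$, then \eqref{eq:short} would bound $t(2^j)$ by a polynomial in $j$, contrary to \eqref{eq:line}. The spectral radius is therefore greater than $1$ and, since $\bigcup_jM^jD$ spans $\RR^e$, some orbit $M^ja$ with $a\in D$ is unbounded. Writing $M^ja=r_jv+O(1)$, we have $r_jMv=r_{j+1}v+O(1)$ with $r_j$ unbounded. Thus, $Mv=\beta v$ for some real $\beta$. The powers of $M$ are bounded on $\RR^e/\RR v$, so $|\beta|>1$, the eigenvalue $\beta$ is simple and all other eigenvalues have modulus at most $1$. Blocking in pairs, which replaces $M$ by $M^2$ and $D$ by $D+MD$, we may assume that $\beta>1$.

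Let $f$ be the minimal polynomial of the algebraic integer $\beta$ and let $fh$ be the characteristic polynomial of $M$. Then $\QQ^e=\ker f(M)\oplus\ker h(M)$, and $v$ lies in the real span of the first summand. By \eqref{eq:line}, the second component of $t(x)$ is bounded. As it lies in a lattice, it takes finitely many values. We may therefore project the digits to the first summand while keeping \eqref{eq:line} and property (1).

Identify this summand with $K=\QQ(\beta)$ so that $M$ acts as $\beta$. The restriction of $\phi$ is non-zero, so it has the form $\Tr(\alpha\,\cdot)$ with $\alpha\ne0$. Rescaling the identification, we may assume that $\phi=\Tr$. The eigenvector $v$ then has coordinate $1$ at the identity embedding of $K$ and $0$ at the others. Hence, $t(x)=x+O(1)$, the difference $\Tr(t(x))-x$ takes finitely many values and
\begin{equation}\label{eq:conjugates}
\sigma(t(x))=O(1)\qquad\text{for every other complex embedding $\sigma$ of $K$.}
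\end{equation}
It only remains to prove the following claim.

\begin{claim}
No conjugate of $\beta$ has modulus $1$.
\end{claim}

Suppose that $|\sigma(\beta)|=1$. Take a deterministic automaton for the language of words $y(x)0^k$, and discard all states that lie on no accepting path. Suppose that $u$ and $u'$ label loops of the same length $l$ at the same state. There are then words $\gamma$ and $\gamma'$ such that $\gamma u^{(0)}\cdots u^{(n-1)}\gamma'$ is accepted for all $n$ and all choices of $u^{(j)}\in\{u,u'\}$. Subtracting the values of two such words and using \eqref{eq:conjugates}, we see that
\[
\sigma([u']_\beta-[u]_\beta)\sum_{j\in J}\sigma(\beta)^{jl}
\]
is bounded uniformly over finite sets $J\subseteq\NN$. But some arc of length $2\pi/3$ contains $\sigma(\beta)^{jl}$ for infinitely many $j$, so the sums are unbounded. Therefore, $[u]_\beta=[u']_\beta$. In other words, the value of a loop is determined by its length and its state.

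Any accepting path can be cut into boundedly many loops, possibly empty, with single letters between them: run to the last visit to the current state, read one more letter and repeat. The accepted words of length at most $n$ thus have only $n^{O(1)}$ distinct values. However, the numbers $t(x)=x+O(1)$ with $0\le x\le2^j$ take $\gg2^j$ distinct values, which contradicts \eqref{eq:short}. This proves the claim and the lemma.
\end{proof}

Both of the remaining results now follow quickly.

\begin{proof}[Proof of Theorem~\ref{thm:integers}]
Take $\beta$, $y$ and $t$ as in Lemma~\ref{lem:pisot}. By Euler's formula, $u_n=\Tr(\beta^n/f'(\beta))$. We show that, for each $m$, the relation
\[
E_m=\{(x,a)\in\ZZ\times\{-m,\ldots,m\}^*:x=\val(a)\}
\]
is regular. The pair consisting of multiplication by $\beta$ on $K$ and the map $\Tr$ is admissible, since $W_p^+=0$ for all primes $p$ and $W_\infty^+$ is the line corresponding to the identity embedding. Let $F$ be the finite set of values of $\Tr(t(x))-x$. By Lemma~\ref{lem:zero}, the condition
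\begin{equation}\label{eq:near}
\Tr(t(x))-\val(a)=\Tr\Big(\sum_j\beta^j\big(y_j(x)-a_j/f'(\beta)\big)\Big)\in F
\end{equation}
is regular in $(x,a)$. It holds when $x=\val(a)$, and it implies that $x-\val(a)\in F-F$. Choose an integer $k>\max(F-F)$. Then $x=\val(a)$ if and only if \eqref{eq:near} holds and $x\equiv\val(a)\pmod k$. This congruence is regular too, because the residue classes modulo $k$ are definable in $(\ZZ,+)$ and $u_n$ is eventually periodic modulo $k$. Hence, $E_m$ is regular.

Any regular relation on $\ZZ$ can be transported along $E_m$ by a first-order formula, so it is $\beta$-recognisable. For the converse, note that $u_n=\beta^n/f'(\beta)+o(1)$ and that some $u_n$ equals $1$. The greedy algorithm therefore shows that, for $m$ large, every integer is the value of a word over $\{-m,\ldots,m\}$. Transporting back along this $E_m$, we see that every $\beta$-recognisable relation is regular.
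\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:order}]
Since $t(x)=x+O(1)$, the set $\{x:t(x)>0\}$ differs from the positive integers in finitely many elements. As $y$ is regular, it suffices to show that $\{w\in D^*:[w]_\beta>0\}$ is regular. Read $w$ from its last letter to its first, keeping track of $c_n=[w_nw_{n+1}\cdots]_\beta$, which satisfies $c_n=w_n+\beta c_{n+1}$. Let $b=\max_{a\in D}|a|/(\beta-1)$. The $c_n$ lie in the finitely generated group $\ZZ[\beta]D$ and their other conjugates are uniformly bounded, so only finitely many possible values lie in $[-b,b]$. Moreover, $c_{n+1}>b$ implies $c_n>b$, while $c_{n+1}<-b$ implies $c_n<-b$. A finite automaton can thus determine the sign of $c_0$, and the reversal of a regular language is regular.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

\noindent
{\bf The isomorphism problem.}
Theorem~\ref{thm:groups} says that an automatic abelian group is described by finitely much algebraic data. It is natural to expect that isomorphism between two such groups can be decided from their automata. We have not proved this. One would need to compute the data from a presentation and then to solve an orbit problem for tuples of $p$-adic lattices and algebraic subspaces.

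\vspace{3mm}
\noindent
{\bf Higher rank.}
Nies and Semukhin~\cite{NS09} found a presentation of $\ZZ^2$ in which no non-trivial cyclic subgroup is regular, so presentations in higher rank are more varied than products of Pisot systems. Theorem~\ref{thm:structure} applies to all of them, and we believe that every presentation of a torsion-free abelian group has the same regular relations as one built from an admissible pair.

\vspace{3mm}
\noindent
{\bf Tree automata.}
Our results concern only presentations by words. If names are finite trees, then the analogue of Lemma~\ref{lem:cells} still holds, but the sets of elements with small names need not have bounded doubling and the proof of Lemma~\ref{lem:split} breaks down. A replacement for that lemma would be a natural route to deciding whether $\QQ$ is tree-automatic.

\end{document}
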